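\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\title{A crepant resolution theorem for the quantum $K$-theory of the Hilbert scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\wt}{wt}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathcal X}
\newcommand{\M}{\overline M}
\newcommand{\oh}{\mathcal O}
\newcommand{\I}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\sT}{\mathsf T}
\newcommand{\sG}{\mathsf G}
\newcommand{\sg}{\mathsf g}
\newcommand{\sH}{\mathsf H}
\newcommand{\sK}{\mathsf K}
\newcommand{\st}{\mathsf t}
\newcommand{\e}{\epsilon}
\newcommand{\fz}{\mathfrak z}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\pf}{\noindent\textsc{Proof:} }
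\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\begin{abstract}
We lift the equivalence between the Gromov-Witten theories of
$\Hilb^n\C^2$ and $\Sym^n\C^2$ to $K$-theory. In every genus, the
quantum $K$-theory of $\Hilb^n\C^2$ is equivalent to the orbifold
Gromov-Witten theory of $\Sym^n\C^4$, and the quantum parameter becomes
a weight of the two new directions.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Overview}
Curve counts on an orbifold are expected to agree with curve counts on
a crepant resolution. Bryan and Graber proved this for the Hilbert-Chow
morphism of the plane \cite[Theorem 3.11]{BG}: the equivariant genus
zero potentials of $\Hilb^n\C^2$ and $\Sym^n\C^2$ coincide when the
quantum parameters satisfy $Q=-e^{iU}$. Pandharipande and Tseng extended
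this to all genera and to descendants \cite{PT}, and Nesterov carried it
to the exceptional classes of any projective surface \cite{N2}. All of
these theorems concern cohomology.

Curves in the Hilbert scheme can also be counted in $K$-theory
\cite{Ok}, and the cohomological invariants are the leading terms of
these counts. We find the orbifold side of the $K$-theoretic counts, in
every genus and with arbitrary insertions. It is the Gromov-Witten
theory of $\Sym^n\C^4$, and the change of variables is $Q=-t_3$, where
$t_3$ is the character of the third coordinate. The correspondence of
\cite{BG,PT} is the limit in which the two new weights become infinite.

The idea of trading $Q$ for a weight of two extra dimensions is due to
Nekrasov and Okounkov \cite{NO}. Brini and Schuler \cite{BS} conjectured
that $K$-theoretic stable pair invariants are Gromov-Witten invariants
of the resulting fivefold; see also \cite{HS}, and \cite{GPS} for local
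curves in degree one. Their conjecture concerns numerical invariants of
a fixed variety. Our genus zero step, Theorem~\ref{vertex}, is a one-leg
vertex form of it. Our main theorem compares classes on the moduli space
of stable curves.

\subsection{Notation}
Let $Y=\Hilb^n\C^2$, with tangent weights $\e_1,\e_2$ on $\C^2$. Let
$\X=[(\C^4)^n/S_n]$, with weights $\e_1,\dots,\e_4$ of sum zero. For
formal variables $u,z$ put
\[
t_j=e^{u\e_j},\quad q=e^{uz},\quad \hbar=t_1t_2,\quad
\delta=\e_1+\e_2,\quad K=\Q(\e_1,\e_3).
\]
We write $\ch$ for $\sum u^i\ch_i$. A series in $Q$ is \emph{rational
along $\hbar=1$} if it is a Laurent series in $\hbar-1$ whose
coefficients are rational in $Q$ and $t_1^{1/2}$. Such a series has a
value at $Q=-t_3$ in $K((u))((\delta))$, and this value determines it.

Boxes of a partition are pairs $(i,j)$ with $i,j\ge0$, rows run in the
$i$ direction, and $c(\lambda)$ is the sum of the contents $i-j$. We use
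the Schur functions $s_\lambda$, the power sums $p_\mu$, and the Hall
pairing, with $\langle p_\mu,p_\mu\rangle=\fz(\mu)$. We write
$(x)_k=\Gamma(x+k)/\Gamma(x)$ and $S(x)=\sinh(x/2)/(x/2)$.

A quasimap to $Y$ carries a rank $n$ bundle $V$ on its domain. Let $\pi$
be the universal curve, and twist the virtual structure sheaf by a level
structure \cite{RZ}:
\[
\widetilde\oh=\oh^{\vir}\otimes\det(R\pi_*\hbar V^\vee)^{-1}.
\]
This is a form of the symmetrized sheaf of \cite{NO}. Let $p$ be the map
from the space of stable quasimaps \cite{CKM} of degree $d=\deg V$ to
$\M_{g,r}$. With push-forward defined by localization, set
\[
\Omega^Y_{g,r}(\gamma_1,\dots,\gamma_r)=\sum_dQ^d\ch
p_*\Big(\widetilde\oh\otimes\prod\mathrm{ev}_i^*\gamma_i\Big).
\]
By the splitting formula \cite{Lee,RZ}, \cite[\S6.5]{Ok}, these classes
form a cohomological field theory (CohFT) for the quantum $K$-metric. We
never impose a unit axiom.

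Over $M_{g,r}$ we may instead use quasimaps from the fibers of the
universal curve, with base points allowed at the markings $x_i$. Let
$Z_g(j_1,\dots,j_r)$ be the resulting series with insertions
$(\hbar^{-n/2}\det V|_{x_i})^{j_i}$, $j_i\geq0$. Degenerating to the
normal cones of the markings gives
\begin{equation}\label{degen}
Z_g(j_1,\dots,j_r)=\Omega^Y_{g,r}\big(c_Y^{(j_1)}(-\psi_1),\dots,
c_Y^{(j_r)}(-\psi_r)\big)\big|_{M_{g,r}}.
\end{equation}
Here $c_Y^{(j)}(z)$ is the capped vertex \cite{Ok} with this insertion
and tangent weight $z$, turned into a vector by the metric.

On the orbifold side, let $1_\mu$ be the class of the sector $\mu$. Put
$\Lambda(x)=x^g-\lambda_1x^{g-1}+\cdots$. For $a=(a_1,\dots,a_4)$ with
product $e(a)$, define $H_\mu(a)$ by
\begin{multline}\label{hodge}
\log\sum_\mu H_\mu(a)\frac{p_\mu}{\fz(\mu)}=
\sum_{g\ge0,\,\ell\ge1}\ \sum_{m_1,\dots,m_\ell\ge1}
\Big(\frac uz\Big)^{2g-2+\ell+\sum m_i}\frac{e(a)^{\ell-1}}{\ell!}\\
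\times\prod_i\frac{m_i^{m_i}p_{m_i}}{m_i!}
\int_{\M_{g,\ell}}\frac{\Lambda(1)\prod_jz^g\Lambda(a_j/z)}{\prod_i(1-m_i\psi_i)}.
\end{multline}
The unstable integrals are $m_1^{-2}$ and $(m_1+m_2)^{-1}$. For $j\ge0$ set
\begin{gather*}
I^{(j)}=\sum_{|\mu|=n}H_\mu\big(\e_1,\e_2,\e_3+jz,\e_4-(j+1)z\big)
\prod_ir_j(\mu_i)\,1_\mu,\\
r_j(m)=\frac{\prod_{b=1}^{m(j+1)-1}(bz/m-\e_4)}
{(-\e_4)^{m-1}\prod_{b=1}^{mj}(\e_3+bz/m)},
\end{gather*}
expanded at $z=0$. These are twisted forms of Nesterov's $I$-function of
a symmetric product \cite{N1}. Let
\[
S_\tau\gamma=\gamma+\sum_{l\geq1,\,b}\frac1{l!}\Big\langle
\gamma,\tau^l,\frac{\phi_b}{z-\psi}\Big\rangle^\X_0\phi^b
\]
be the fundamental solution of $\X$, where $\phi_b,\phi^b$ are dual
bases. Induction on powers of $u$ gives a unique
$\tau=u1_{(2)}+O(u^2)$ for which $S_\tau^{-1}I^{(0)}$ has no $z^{-1}$
term. We put $c_\X^{(j)}(z)=S_\tau^{-1}I^{(j)}$.

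Let $\Omega^\tau$ be the Gromov-Witten CohFT of $\X$ at the point
$\tau$. We will see that $c_\X^{(0)}=1+O(u)$ has no negative powers of
$z$. So we may translate $\Omega^\tau$ by $\st(z)=z-zc_\X^{(0)}(-z)$:
\[
\Omega^\X_{g,r}(\gamma_1,\dots,\gamma_r)=\sum_{l\ge0}\frac1{l!}\,
p_*\Omega^\tau_{g,r+l}\big(\gamma_1,\dots,\gamma_r,
\st(\psi_{r+1}),\dots,\st(\psi_{r+l})\big).
\]

\subsection{The Theorem}

\begin{thm}\label{main}
Let $n\ge1$, let $2g-2+r>0$, and put $N=(-u^2/\e_4^2)^n$. The classes
$Z_g$ and $\Omega^Y_{g,r}$ are rational along $\hbar=1$. After the
substitution $Q=-t_3$, the following hold.
\begin{enumerate}
\item The series $c_\X^{(j)}$ contain no negative powers of $z$.
\item In the cohomology of $M_{g,r}$,
\[
Z_g(j_1,\dots,j_r)=N^{g-1}\,\Omega^\X_{g,r}\big(c_\X^{(j_1)}(-\psi_1),
\dots,c_\X^{(j_r)}(-\psi_r)\big).
\]
\item There is a unique isomorphism $L(z)$, a power series in $z$, with
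$L(z)c_Y^{(j)}(-z)=c_\X^{(j)}(-z)$ for all $j$. It is symplectic, and on
$\M_{g,r}$ we have
\[
\Omega^Y=L^{-1}\cdot\big(N^{g-1}\Omega^\X\big).
\]
The dot is Givental's sum over stable graphs, with $L(\psi_i)$ on the legs.
\end{enumerate}
\end{thm}

\begin{remark}
Any two semisimple CohFTs of the same rank are related by some
translation and some element of Givental's group. The content of the
theorem is that $\tau$, $\st$ and $c_\X^{(j)}$ are defined from the
orbifold alone. Their coefficients are polynomial in the weights, up to
powers of $\e_3\e_4$.
\end{remark}

\begin{remark}
Two features differ from the cohomological theorem. The map $L$ may
depend on $z$, so that (3) has boundary terms. Also, we continue in $Q$
one power of $\hbar-1$ at a time, and we do not claim that the
unexpanded classes are rational. The cohomological limit is described in
subsection~\ref{limit}.
\end{remark}

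The main step is an identity between \eqref{hodge} and the vertex
function of $Y$. We prove it on the hyperplanes
\begin{equation}\label{hyp}
\delta=(k-1)z,\qquad k=1,2,3,\dots.
\end{equation}
Section~\ref{sym} characterizes the Hodge series by three properties.
Sections~\ref{hilb} and~\ref{strings} verify them for the vertex.
Section~\ref{equiv} passes to all genera.

\section{The symmetric product}\label{sym}

\subsection{Three properties}
Let $\gamma(x)=\exp\sum_{j\ge1}B_{2j}x^{1-2j}/(2j(2j-1))$ be Stirling's
series. In Sections~\ref{sym} and~\ref{hilb} we take
$a=(\e_1,\e_2,\e_3,\e_4-z)$. Choose $e(a)^{1/2}\in K[[\delta,z]]$ with
constant term $-\e_1\e_3$, and put
\begin{gather*}
w=\frac{u\,e(a)^{1/2}}z,\qquad
\Gamma_m=\prod_j\frac{\gamma(a_j/z)^m}{\gamma(ma_j/z)},\qquad
G_m=w^{m-1}\Gamma_m\frac{m^{m-2}}{m!},\\
\sH=\sum_\mu H_\mu(a)\prod_i\big(e(a)^{(\mu_i-1)/2}\Gamma_{\mu_i}\big)
\frac{p_\mu}{\fz(\mu)}.
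\end{gather*}
Then
\begin{equation}\label{logH}
\log\sH=\sum\frac{w^{2g-2+\ell}}{\ell!}
\prod_i\frac{(wm_i)^{m_i}\Gamma_{m_i}p_{m_i}}{m_i!}
\int\frac{\Lambda(1)\prod_j(z/a_j)^g\Lambda(a_j/z)}{\prod_i(1-m_i\psi_i)}.
\end{equation}
We now restrict to a hyperplane \eqref{hyp}, where $\sH$ has
coefficients in $K[[z,w]]$. In units with $z=1$, Stirling's formula gives
\begin{equation}\label{Gm}
G_m=u^{m-1}\frac{b_m}{b_1^m},\qquad
b_m=\frac{(m\e_3+1)_{km-1}}{m!\,(-m\e_1)_{(k-1)m+1}}.
\end{equation}
Let $\Delta$ be the cut-and-join operator, $\Delta s_\lambda=c(\lambda)s_\lambda$.

\begin{proposition}\label{props}
The series $v=\sH$ has the following properties.
\begin{enumerate}
\item[(a)] $\langle v,1\rangle=1$ and $\langle v,p_\mu\rangle=O(w^{|\mu|-\ell(\mu)})$.
\item[(b)] The coefficient of each power of $z$ in $e^{-w\Delta}v$
involves only finitely many powers of $w$.
\item[(c)] For each $\nu$,
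$\langle v,p_mp_\nu\rangle=mG_m\big(\langle v,p_\nu\rangle+m^2\rho_\nu(m)\big)$,
where each coefficient of $\rho_\nu$ in $z,w$ is a rational function of
$m$, regular at $m=0$.
\end{enumerate}
\end{proposition}

\pf Property (a) is visible in \eqref{logH}. The term $(g,\ell)=(0,1)$
of $m\partial_{p_m}\log\sH$ is $mG_m$. Every other term is $m^3G_m$
times a polynomial in $m$ or a multiple of $(m+m')^{-1}$. This gives (c).

For (b), modify \eqref{logH} as follows. Replace the product over $j$ by
$\exp\sum s_j(2j)!\ch_{2j-1}(\mathbb E)/B_{2j}$, and replace $\Gamma_m$
by $\exp\sum s_jm^{1-2j}$. Allow further markings, counted in $\ell$,
which carry $\sum\xi_i\psi^i$, and allow stable components without any
$p_m$. Include one new unstable term,
$\int_{\M_{0,2}}\psi_2^i/(1-m\psi_1)=(-1)^im^{-i-1}$. Call the
exponential of the result $\mathcal Z(\xi,s)$. Faber's form of Mumford's
formula \cite{FP} reads
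\[
\partial_{s_j}\mathcal Z=\Big(w^{-1}\partial_{\xi_{2j}}
-\sum_i\xi_i\partial_{\xi_{i+2j-1}}
+\frac12\sum_{i=0}^{2j-2}(-1)^i\partial_{\xi_i}\partial_{\xi_{2j-2-i}}\Big)\mathcal Z.
\]
Here the derivatives of the new unstable term supply exactly the terms
produced by the factor $\exp\sum s_jm^{1-2j}$.

By the ELSV formula \cite{ELSV}, $\mathcal Z(0,0)=e^{w\Delta}e^{p_1}$.
At $s=0$, the derivative $\partial_{\xi_i}$ is the coefficient of $m^i$
in the Laurent expansion at $m=0$ of $m!(wm)^{-m}\partial_{p_m}$. In the
operator formalism of \cite[\S2]{OP1}, conjugation by
$e^{w\Delta}e^{p_1}$ turns the latter into
\[
\frac{S(mw)^m}m\sum_{i\in\Z}\big(2\sinh\tfrac{mw}2\big)^i
\frac{m!}{(m+i)!}\,\mathcal E_{-i}(mw),
\]
where $\mathcal E_{-i}$ raises degrees by $i$. On a polynomial in the
$p_l$, only finitely many negative $i$ contribute, and the term $i>0$ is
$O(m^{i-1})$. So each coefficient in $m$ preserves
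$\Q[w^{\pm1}][p_1,p_2,\dots]$. Hence every coefficient of
$\mathcal Z(0,s)$ equals $e^{w\Delta}(fe^{p_1})$ with $f$ in this ring.

To obtain $\sH$, we set
$s_j=-\frac{B_{2j}}{2j(2j-1)}\sum_l(z/a_l)^{2j-1}$, divide by the
constant term, and rescale each degree by a series independent of $w$.
This proves (b). \qed

\subsection{Uniqueness}

\begin{proposition}\label{unique}
At most one series with coefficients in $K[[z,w]]$ satisfies (a), (b) and (c).
\end{proposition}

\pf Let $D$ be the lowest nonzero $z$-coefficient of the difference of
two solutions. Put $\|\mu\|=|\mu|-\ell(\mu)$. The cut part
$\Delta_+=\frac12\sum(i+j)p_ip_j\partial_{p_{i+j}}$ of $\Delta$ lowers
$\|\mu\|$ by one, and the join part raises it by one. By (a), there is a
least $h$ for which the functional
\[
\chi(p_\mu)=[w^{\|\mu\|+h}]\langle e^{-w\Delta}D,p_\mu\rangle
\]
is nonzero. Then
$[w^{\|\mu\|+h}]\langle D,p_\mu\rangle=\chi(e^{\Delta_+}p_\mu)$. Divide
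this number by $\prod\mu_i^{\mu_i-1}/\mu_i!$ and call the result
$\Psi(\mu)$. We have $\Psi\ne0$ and $\Psi(\emptyset)=0$. By (c),
$\Psi(m\cup\nu)$ is rational in $m$, and
\begin{equation}\label{Psi}
\Psi(m\cup\nu)=\Psi(\nu)+O(m^2).
\end{equation}

The operator $e^{\Delta_+}$ is a ring automorphism. With
$q_i=p_i/p_1^i$, Lagrange inversion gives
\[
e^{\Delta_+}p_m=\frac1m[x^m]e^{m\sum p_ix^i}=\frac{m^{m-1}}{m!}p_1^mE_m,
\qquad
E_m=\Big(1+\frac{\partial_x}m\Big)^me^{m\sum_{i\ge2}q_ix^i}\Big|_{x=0}.
\]
The logarithm of $E_m$ is a sum over connected graphs, with a factor $m$
for each vertex and $m^{-1}$ for each edge. So its coefficients lie in
$m\Q[m^{-1}]$. By (b), $\chi(p_\mu)$ vanishes for large $\|\mu\|$, so
only finitely many monomials in the $q_i$ matter. It follows that
\[
\Psi(\mu)=\Phi(|\mu|;P_0,P_{-1},\dots,P_{-l}),\qquad P_j=\sum_i\mu_i^j,
\]
where $\Phi(n;P)$ is a polynomial in $P$, and both $l$ and the degree
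are bounded independently of $n$.

For large $n$, such a polynomial is determined by its values on the
partitions of $n$. Indeed, we may vary the multiplicities of the parts
$2,\dots,l+2$ independently and fill up with ones, and the matrix
$(i^j-i)$ is invertible. Applying this to $\nu$ in \eqref{Psi} shows
that $\Phi$ is rational in $n$ for large $n$, and that
\[
\Phi(n+m;P_0+1,P_{-1}+m^{-1},\dots)=\Phi(n;P)+O(m^2)
\]
identically in $P$. Let $\Phi_d$ be the part of top degree in $P$. The
terms of degree $d$ give $\partial_n\Phi_d=0$. The terms of degree $d-1$
then give $\sum_{j\le0}m^j\partial_{P_j}\Phi_d=O(m)$. So $\Phi$ is
constant. Now \eqref{Psi} shows that every $\Psi(\nu)$ equals this
constant, which is therefore $\Psi(\emptyset)=0$. This is a
contradiction. \qed

\section{The Hilbert scheme}\label{hilb}

\subsection{The vertex}
The fixed quasimaps from $\mathbb A^1$ to $Y$ with generic value
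$\lambda$ correspond to reverse plane partitions $\sigma$ of shape
$\lambda$. The weights of $V$ at the origin are
$x^\sigma_{(i,j)}=\sigma(i,j)z-i\e_1-j\e_2$. Put
$\{\alpha\}=e^\alpha+e^{\delta-\alpha}$ and
\[
T(x)=\sum_i\{x_i\}+\sum_{i,j}\big(\{x_i-x_j+\e_1\}-\{x_i-x_j\}\big),
\qquad T_\sigma=\frac{T(x^\sigma)-T(x^0)}{1-e^{-z}}.
\]
Then $T(x^0)=T_\lambda Y=\sum_\square\{\alpha_\square\}$, where
$\alpha_\square=(\mathrm{arm}+1)\e_1-\mathrm{leg}\cdot\e_2$. The vertex
function of $\widetilde\oh$ is
\[
V_\lambda(Q)=\sum_\sigma\big(Q\sqrt{\hbar q}\big)^{|\sigma|}
\prod_{\alpha\in T_\sigma}\frac1{2\sinh(u\alpha/2)},
\]
with weights counted with their signed multiplicities. The series
\[
\beta(\alpha)=-\sum_{j\ge1}\frac{B_{2j}(uz)^{2j}}{2j\,(2j+1)!}B_{2j+1}(1+\alpha/z)
\]
satisfies $\beta(\alpha)-\beta(\alpha-z)=-\log S(u\alpha)$ and
$\beta(-z-\alpha)=-\beta(\alpha)$. Put $\theta=\e_3+(\delta+z)/2$ and
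\[
\widehat F(x)=\exp\Big(\frac{u\theta}z\sum_i(x_i-\delta/2)
+\sum_{\alpha\in T(x)}\beta(\alpha)\Big),\qquad
\wt(\sigma)=(-1)^{|\sigma|}\prod_{\alpha\in T_\sigma}\alpha^{-1}.
\]
At $Q=-t_3$, the term $\sigma$ of $\widehat F(x^0)V_\lambda$ is
$\wt(\sigma)\widehat F(x^\sigma)$.

\subsection{Residues}
Set $z=1$ and $k=\delta+1$. Take $\e_1$ generic and $k$ near a positive
integer. Define
\[
f(x)=\frac{\Gamma(k-x)}{\Gamma(-x)},\quad
\zeta(x)=\frac{f(x)f(x+\delta)}{f(x+\e_1)f(x+\e_2)},\quad
\mathsf Y(x;s)=\frac1{f(x)}\prod_i\zeta(x-s_i).
\]
A \emph{test function} is a symmetric holomorphic germ along
$(\Z+\Z\e_1)^n$, supported at finitely many points. For $c\in\Z$ put
\[
(\mathsf E_cF)(s)=\frac1{f(\e_1)}\sum_{p\in\Z}\oint_{p-c\e_1}
\mathsf Y(x;s)F(s,x)\frac{dx}{2\pi i}.
\]
The circles are small, but much larger than the distances from $s$ to
the lattice and from $k$ to $\Z$. The result is a test function,
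holomorphic in $k$. Let $e_c$ be the operator on Schur functions which
adds a box of content $c$.

\begin{lemma}\label{res}
Let $k$ be generic. If $e_{c_n}\cdots e_{c_1}1=0$, then
$\mathsf E_{c_1}\cdots\mathsf E_{c_n}F=0$. If
$e_{c_n}\cdots e_{c_1}1=s_\lambda$, then
\[
\mathsf E_{c_1}\cdots\mathsf E_{c_n}F=C\sum_\sigma\wt(\sigma)F(x^\sigma).
\]
As $k$ tends to an integer, $C$ tends to
$C_\lambda=(-\Gamma(k))^{-n}\prod_\square f(\alpha_\square)^{-1}$.
\end{lemma}

\pf We use induction and a cancellation of poles familiar from
$qq$-characters \cite{Nek}. Since
\begin{multline}\label{addT}
T(s,x)-T(s)=\{\e_1\}-\{0\}+\{x\}\\
+\sum_i\big(\{x-s_i+\e_1\}+\{x-s_i+\e_2\}-\{x-s_i\}-\{x-s_i+\delta\}\big),
\end{multline}
raising one entry $x$ of a reverse plane partition multiplies $\wt$ by
the rational function $\mathsf Y(x+1;s)/\mathsf Y(x;s)$, where $s$ lists
the other entries. None of its linear factors vanishes if the result is
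again a reverse plane partition.

Let $\sigma$ have shape $\nu$. Put $\chi_p(i,j)=1$ if $(i,j)\in\nu$ and
$p\ge\sigma(i,j)$, and $\chi_p(i,j)=0$ otherwise. The order of the pole
of $\mathsf Y(x;x^\sigma)$ at $p-i\e_1-j\e_2$ is $A-B-[p=\sigma(i,j)]$,
where
\begin{align*}
A&=[i=j=0,\ p\ge0]+\chi_p(i-1,j)+\chi_p(i,j-1)-\chi_p(i-1,j-1),\\
B&=[i=j=-1,\ p\ge1]+\chi_{p-1}(i+1,j)+\chi_{p-1}(i,j+1)-\chi_{p-1}(i+1,j+1).
\end{align*}
Monotonicity of $\sigma$ gives $A\le1$ and $B\ge0$. Both are equalities
exactly when $(i,j)$ lies in $\nu$ or is addable, and $p$ is an allowed
entry there.

Suppose $(i,j)\in\nu$, and fix the other entries $s$. As a function of
$p=\sigma(i,j)$, the weight $\wt(\sigma)$ is proportional to the residue
$R(p)$ of $\mathsf Y(x;s)$, because both obey the same recursion. The
pole at another allowed value $p'$ therefore contributes
$R(p)R(p')\zeta(p'-p)$ times a symmetric function of $p,p'$. But
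\[
\zeta(d)=-d\prod_{\alpha\in\{k,-\e_1,-\e_2\}}\frac{\Gamma(\alpha-d)}{\Gamma(1-\alpha-d)}
\]
is odd on the integers. So these contributions cancel.

Suppose $(i,j)$ is addable, giving the shape $\lambda$. Then
$\wt(\sigma)\Res\mathsf Y$ and the weight of the enlarged filling change
by the same factor when any entry is raised, since $\zeta(x)/\zeta(-x)$
is periodic. Their ratio is thus a constant, which we compute at the
zero filling. There $\mathsf Y$ telescopes to
\[
\prod_{\text{removable}}f(x-x_\square+\delta)\Big/\prod_{\text{addable}}f(x-x_\square).
\]
We have $\Res_0f^{-1}=-1/\Gamma(k)$, and $f(\delta-\alpha)=\pm f(\alpha)$
for integral $k$. So \eqref{addT} identifies the constant, divided by
$f(\e_1)$, with $\pm C_\lambda/C_\nu$. The sign is $+$, as one sees for
$\e_1\to\infty$ from the interlacing of addable and removable contents. \qed

\medskip
Now let $k$ be a positive integer. The full integrand is the symmetric
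rational function
$\prod f(x_i)^{-1}\prod_{i\ne j}f(x_i-x_j)/\prod_{i,j}f(x_i-x_j+\e_1)$,
so finite support is no longer needed. We obtain a linear map $\I$ from
symmetric functions to functionals, with $\I(1)$ the identity and
$\I(e_cv)(F)=\I(v)(\mathsf E_cF)$.

Apply Lemma~\ref{res} to $\widehat F$, cut off to each value of
$\sum x_i$ in turn. Only finitely many iterated residues are nonzero.
Hence $V_\lambda$ is a polynomial in $Q$ on the hyperplane \eqref{hyp},
equal to $1$ if $k=1$, and
\begin{equation}\label{IV}
\I(s_\lambda)(\widehat F)=C_\lambda\widehat F(x^0)V_\lambda(-t_3).
\end{equation}

\begin{lemma}\label{wkb}
For general parameters,
\[
\log V_\lambda=\sum_{i\ge0,\,j\ge1}(uz)^{i-1}(u\delta)^jW_{ij}(Q,t_1).
\]
The series $e^{W_{01}}$ and all the other $W_{ij}$ are rational in $Q$
and $t_1^{1/2}$.
\end{lemma}

\pf Quasimaps from $\mathbb P^1$ are proper over the coarse symmetric
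product. So their fixed locus for the subtorus $q=\hbar=1$ is proper. It
is a disjoint union over $\lambda$, and the contribution of each piece
is regular at the generic point of this subtorus. With $(\det V|_0)^j$
inserted, the contribution is a unit times
$V_\lambda(Qq^j)\,V_\lambda(Q)|_{z\to-z}$. Hence
$V_\lambda(Qq)/V_\lambda(Q)$ is regular there, and so is
$(q^d-1)[Q^d]\log V_\lambda$. This gives the expansion. The terms with
$j=0$ vanish by the case $k=1$.

On \eqref{hyp}, the polynomial $V_\lambda$ equals $e^{(k-1)W_{01}}$ at
$z=0$. So $e^{W_{01}}$ is a polynomial in $Q$, and
$\sum_{i+j=l}(k-1)^jW_{ij}$ is rational for all $k$ and all $l\ge2$. Now
vary $k$. \qed

\medskip
We may therefore substitute $Q=-t_3$ and define
\[
v_\lambda=\frac{\dim\lambda}{n!}
\exp\big[\log\widehat F(x^0)+\log V_\lambda(-t_3)\big]_+,
\]
where $[\ ]_+$ keeps the positive powers of $u$. The exponent lies in
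$z^{-1}uK[[z,\delta,u]]$.

\subsection{Power sums and strings}
Return to $z=1$ and integral $k$, and put $\kappa=-\e_1$. For
$d\in\{0,\dots,k-1\}^{m-1}$, the \emph{string} $x^d$ is given by
$x_{i+1}=x_i+\kappa+d_i$. Let $\varpi_d$ be the iterated residue along
it, in $x_2,\dots,x_m$, of
\[
\prod_{i\ne j}(x_i-x_j)_k\Big/\prod_{i,j}(x_i-x_j+\kappa)_k .
\]
By the Murnaghan-Nakayama rule,
$p_m=\sum_c[e_{c+m-1},[\dots,[e_{c+1},e_c]]]$. Each commutator exchanges
two nested contours and leaves the residues between them. Therefore
\begin{equation}\label{strip}
\I(p_mv)(F)=\I(v)\Big(\oint\frac{dx_1}{2\pi i}\sum_d\varpi_d\,
F(s,x^d)\prod_i\mathsf Y(x_i^d;s)\Big),
\end{equation}
where the contour encloses all the poles. This is an exact analogue of
the cluster expansion of \cite{NS}.

For a translation invariant symmetric polynomial $\Phi$, put
$\cL_m(\Phi)=\sum_d\varpi_d\Phi(x^d)$. For a polynomial $M$ in the power
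sums $p_0=m,p_1,p_2,\dots$, put
\[
\langle M\rangle_m=\frac1{m\cL_m(1)}\,
\cL_m\Big(\sum_jM(x_1-x_j,\dots,x_m-x_j)\Big).
\]
The following is proved in Section~\ref{strings}.

\begin{proposition}\label{moments}
We have
\[
\cL_m(1)=\frac{\Gamma(km)}{\Gamma(k)^m\,\Gamma(m)\,(m\kappa)_{(k-1)m+1}}.
\]
If $M\ne1$ is a monomial, then $\langle M\rangle_m\in m\,\Q(\kappa)[m]$.
\end{proposition}

\begin{thm}\label{vertex}
For general parameters, $\sH=\sum_\lambda v_\lambda s_\lambda$.
\end{thm}

\pf Each $u$-coefficient of either side is a power series in $z,\delta$
divided by a power of $z$. So it suffices to work on the hyperplanes
\eqref{hyp}. Put
\[
v=\sum_\lambda\big((-1)^ku^{k-1}b_1/\Gamma(k)\big)^{-|\lambda|}\,
\I(s_\lambda)(\widehat F)\,s_\lambda,
\]
and restore $z$ by homogeneity. We verify the properties of
Proposition~\ref{props}.

\smallskip\noindent{\bf Step 1}: Multiplying the integrand by
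$\widehat F$ inserts $\prod e^{u\theta(x_i-\delta/2)}$ and replaces
$f(x)$ by $f(x)\prod_{b=0}^{k-1}S(u(x-b))$. Thus for $F=\widehat F$, the
function in brackets in \eqref{strip} is $\widehat F(s)\,\Xi(s)$, where
\[
\Xi=(-1)^{km}u^{km-1}\cL_m(1)\Res_{X=0}\,e^{m\phi(X)}
\Big\langle B\exp\sum_{l\ge1}\frac{u^l\phi^{(l)}(X)}{l!}p_l\Big\rangle_m .
\]
Here we used $X=u(x_j-\delta/2)$ as the variable of integration and
averaged over $j$. The factor $B=1+O(u)$ comes from pairs within the
string. It is a series in the sums $\sum_{i,j}(x_i-x_j)^l$, $l\ge0$,
with coefficients independent of $m$. The one-body exponent is
\[
\phi=\phi_0+\phi_+,\qquad\phi_0=\theta X-k\log(2\sinh(X/2)).
\]
The correction $\phi_+=O(u)$ has coefficients polynomial in $s$, and it
involves only derivatives of $\log\sinh(X/2)$ of order at least two.
With $\mathsf c=\coth(X/2)$, these lie in the ideal
$J=(\mathsf c^2-1)$ of the polynomial ring in $\mathsf c$.

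We have $\Res e^{m\phi_0}=(m\e_3+1)_{km-1}/\Gamma(km)$. Let
$E(P)=\Res(Pe^{m\phi_0})/\Res e^{m\phi_0}$. By
Proposition~\ref{moments} and \eqref{Gm}, the normalized $\Xi$ equals
\begin{equation}\label{Xi}
mG_m\,E\Big(e^{m\phi_+}\Big\langle B\exp\sum_{l\ge1}
\frac{u^l\phi^{(l)}}{l!}p_l\Big\rangle_m\Big).
\end{equation}

\smallskip\noindent{\bf Step 2}: We prove (c). All estimates refer to
$m=0$. Integration by parts gives
\[
jE\big(\mathsf c^{j-1}(1-\mathsf c^2)\big)=-mE\big(\mathsf c^j(2\theta-k\mathsf c)\big).
\]
So $E$ has only the denominators $j+km$ with $j\ge1$, and it is $O(m)$ on $J$.

By Proposition~\ref{moments}, $\langle BM\rangle_m=O(m)$ for monomials
$M\ne1$. A translation invariant symmetric $\Phi$ satisfies
$\langle\Phi\sum_{i,j}(x_i-x_j)^l\rangle_m=m\langle\Phi p_l\rangle_m$,
so $\langle B\rangle_m=1+O(m^2)$. Next, raise
$p_1(x-x_i)=p_1(x-x_j)-m(x_i-x_j)$ to the power $l\ge1$ and sum over $i$
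and $j$. This gives
\[
l\langle Bp_1^l\rangle_m=\sum_{h\ge2}(-1)^h\binom lhm^{h-1}
\langle Bp_1^{l-h}p_h\rangle_m=O(m^2).
\]
Every remaining term of \eqref{Xi} contains $m\phi_+$ or some
$\phi^{(l)}p_l$ with $l\ge2$. It is $O(m)$ times an element of $J$. So
\eqref{Xi} is $mG_m(1+O(m^2))$. No denominator involves both $m$ and the
weights, so this survives expansion in $z$.

\smallskip\noindent{\bf Step 3}: The function $\widehat F$ is a power
series in $u$ and the $ux_i$. At $x=\infty$, the coefficient of
$x^{-k-l}$ in $\mathsf Y(x;s)$ has degree at most $l$ in $s$. So the
bracket in \eqref{strip} takes such power series to $u^{km-1}$ times
such power series. This proves (a).

By \eqref{Xi} with $m=1$, we have $\langle v,p_1^n\rangle=1+O(u)$. Hence
$\langle v,s_\lambda\rangle=\dim\lambda/n!+O(u)$, and \eqref{IV} shows
that $\langle v,s_\lambda\rangle=v_\lambda$. (The expansions in $u$ and
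in $z$ commute here. Near $q=1$ the denominators of $V_\lambda$ are
$1-t_1^iq^j$ with $i\ne0$, and each is $u$ times a unit of $K[[z,u]]$.)

Finally, $\log V_\lambda$ and $\beta(\alpha)+\beta(\delta-\alpha)$ are
regular in $z$ on the hyperplane. So
$e^{-wc(\lambda)}v_\lambda\in K[[z,u]]$. Since $u$ is a unit times $wz$,
the coefficient of $z^l$ has degree at most $l$ in $w$. This is (b), and
Proposition~\ref{unique} completes the proof. \qed

\medskip
We record what \eqref{IV} says about the normalization. With $z=1$,
\begin{equation}\label{norm}
\widehat F(x^0)V_\lambda(-t_3)=v_\lambda\,
\big((-u)^{k-1}(\e_3+1)_{k-1}\big)^n\prod_\square\frac{f(\alpha_\square)}{f(\e_1)}.
\end{equation}
Take logarithms and use Stirling's formula. Both sides then have
expansions of the shape in Lemma~\ref{wkb}, and they agree on every
hyperplane. So \eqref{norm} holds for general $k$.

\section{The moments of a string}\label{strings}

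We prove Proposition~\ref{moments} by expressing $\cL_m$ as a trace. For
fixed $m$ the moments are rational in $\kappa$. So we may compute them
at $\kappa=-r/m$, with $r\ge km$ prime to $m$.

\subsection{A trace}
On Laurent polynomials in $y_1,\dots,y_m$, consider the operators
\[
D_i=y_i\Big(\partial_{y_i}+\kappa\sum_{l\ne i}\frac{1}{y_i-y_l}(1-s_{il})\Big),
\]
where $s_{il}$ is a transposition. Berest, Etingof and Ginzburg
\cite{BEG} provide a graded quotient ring $\mathcal N$ on which $S_m$
and the $D_i$ act. In it the $y_i-y_l$ are nilpotent, and the invariants
of degree zero have dimension $n_0=(m+r-1)!/(m!\,r!)$. Let
$y\in\mathcal N$ be the $m$th root of $\prod y_i$ which agrees with the
$y_i$ modulo nilpotents. Then
$\mathcal N=\C[y^{\pm1}]\otimes\mathcal N_0$. With $\partial=y\,d/dy$,
each $D_i$ is $\partial/m$ plus a constant matrix.

Let $a$ be a new scalar parameter, and put
\[
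\sg(y)=y^{-a}(1-y)^{\kappa-1},\quad\sG=\prod\sg(y_i),\quad
\omega=\partial\log\sg,\quad R=\C[\omega^{\pm1}].
\]
Then $(1-\kappa)\partial\omega=(\omega+a)(\omega+a+1-\kappa)$. This
element generates the ideal $R_0\subset R$ of functions vanishing at
$y=0$ and $y=\infty$. Define a functional $\ell$ on $R$ by
\[
\ell(1)=1,\qquad\ell(\partial\omega/\omega)=0,\qquad
j\,\ell(\omega^{j-1}\partial\omega)=-m\,\ell(\omega^{j+1})\quad(j\in\Z).
\]
These equations are triangular, and $\ell$ kills the image of
$\partial+m\omega$. Its values are rational in $m,\kappa,a$ and regular
at $a=-k$. The only denominators involving $m$ are $j+m(1-\kappa)$ with
$j\ge1$. Its values on $R_0$ vanish at $m=0$.

For $\varphi\in R$ and $j\in\Z$, let
$\sT(\varphi,j)=\sum_i\varphi(y_i)D_i^j$. This is a matrix
pseudodifferential operator in $y$, which we restrict to the invariants.
The \emph{order} of a product of such operators will mean the sum of the
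$j$'s. Let $\mathrm{res}$ be Adler's residue, the trace of the
coefficient of $\partial^{-1}$. It takes commutators to derivatives. Put
\[
\Tr O=\ell\big(\sg^{-m}\,\mathrm{res}(O\sG)\big)/(m^2n_0).
\]
Then $\Tr$ vanishes in orders below $-1$, and
\begin{equation}\label{trace}
\Tr(PO)=\Tr(O\,\sG P\sG^{-1}),\qquad\Tr\sT(\varphi,-1)=\ell(\varphi).
\end{equation}

\begin{lemma}\label{reduce}
For each product $O$ of operators $\sT(\varphi,j)$ there is
$\xi_O\in R$, rational in $\kappa,a$ and independent of $m$, with
$\Tr O=\ell(\xi_O)$. Unless $O$ is a single factor $\sT(\varphi,-1)$, we
may take $\xi_O\in R_0$.
\end{lemma}

\pf Write $\varphi_i=\varphi(y_i)$ and
$\varphi_{il}=y_i(\varphi_i-\varphi_l)/(y_i-y_l)\in R\otimes R$. For $i\ne l$,
\begin{gather*}
[D_i,\varphi_l]=-\kappa\varphi_{il}s_{il},\qquad
[D_i,\varphi_i]=(\partial\varphi)_i+\kappa\sum_{l\ne i}\varphi_{il}s_{il},\\
[D_i,D_l]=-\kappa(D_i-D_l)s_{il}.
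\end{gather*}
These relations, and those they imply for $D_i^{-1}$, lower the order.
Given a word summed over its indices, we move the functions to the left
and the permutations to the right, where they act trivially. We then
apply inclusion-exclusion to coinciding indices, and repeat. This
rewrites the word as a series of products of $\sT$'s, finite in each
order, with coefficients independent of $m$. In particular
\begin{align}
\sT(\varphi,j)-\sG\sT(\varphi,j)\sG^{-1}&=\sT(j\omega\varphi,j-1)+\cdots,\label{conj}\\
[\sT(\varphi,j),\sT(\psi,j')]&=\sT(j\varphi\partial\psi-j'\psi\partial\varphi,j+j'-1)+\cdots,\label{comm}
\end{align}
where the dots have lower order. For $j>0$, no negative powers occur in
\eqref{conj}. In \eqref{comm} the two-index terms of top order cancel.
The first two relations contribute the symbol
\[
\frac\kappa2\sum_{i\ne l}(\varphi_i\psi_l-\varphi_l\psi_i)
\frac{(D_i^j-D_l^j)(D_i^{j'}-D_l^{j'})}{D_i-D_l},
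\]
and the third contributes its negative.

We claim that the one-factor terms of \eqref{comm} have coefficients in
$R_0$. The functions $\partial\varphi$ and $\varphi_{il}$ vanish when
all variables are $0$ and when all are $\infty$, and rewriting preserves
this property. The only term created without such a function is
$\sum_{i\ne l}\varphi_i\psi_l[D_i^j,D_l^{j'}]$. Now $D_i,D_l,s_{il}$
satisfy the relations of a degenerate affine Hecke algebra, whose
spherical subalgebra is commutative. So
$[D_i^j+D_l^j,D_i^{j'}+D_l^{j'}]$ kills invariants. We may thus replace
$\varphi_i\psi_l$ by its antisymmetrization, which has the same
vanishing property.

We now use induction on the order, and then on the number of factors. If
$O$ has order at least $-1$ and is not a single factor
$\sT(\varphi,-1)$, it has a factor with $j\ge0$. By \eqref{comm} we may
assume $O=\sT(\varphi,j)O'$. Let $P=\sT(\varphi/((j+1)\omega),j+1)$ and
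$P'=\sG P\sG^{-1}$. By \eqref{trace},
\[
\Tr\big((P-P')O'\big)=\Tr[O',P'].
\]
The left side is $\Tr O$ plus terms of lower order. The terms on the
right have lower order, or the same order and fewer factors. A single
factor $\sT(\psi,-1)$ arises only from \eqref{comm}, so it has
$\psi\in R_0$. \qed

\subsection{Jack polynomials}
Let $P_\nu$, for $\nu_1\ge\dots\ge\nu_m$, be the Jack Laurent
polynomials with parameter $1/\kappa$ \cite[VI.10]{Ma}. Put
$x_i=\nu_i+(m-i)\kappa$ and $x_{ij}=x_i-x_j$. The operator $\sT(1,j)$
acts on $P_\nu$ by
\[
\sum_ix_i^j\prod_{l\ne i}(1-\kappa/x_{il});
\]
see \cite{DG}. The formula extends to $j<0$ in large degrees, where
$D_i^{-1}$ is a polynomial in $D_i$. Expand $\prod(1-\kappa/(X-x_i))$ at
$X=\infty$ and at $X=0$. This expresses each $\sum x_i^j$, $j\geq-1$, as
a series in the $\sT(1,j')$ which is independent of $m$ and has no
constant term.

At $\kappa=-r/m$ the $x_i$ are distinct modulo $\Z$. So the joint
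spectrum is simple, and every $P_\nu$ is defined. The evaluation formula
\[
P_\nu(1,\dots,1)=\prod_{i<j}
\frac{((j-i+1)\kappa)_{\nu_i-\nu_j}}{((j-i)\kappa)_{\nu_i-\nu_j}}
\]
shows that $P_\nu\ne0$ in $\mathcal N$ if $\nu_1-\nu_m\le r$. Put
$d_i=\nu_i-\nu_{i+1}$ and $d_m=r-\nu_1+\nu_m$. The $\nu$ of this kind
with $|\nu|=0$ correspond to compositions $(d_1,\dots,d_m)$ of $r$ up to
rotation, and rotation only translates the set $\{x_i\}$. There are
$n_0$ of them, so they give a basis of $\mathcal N_0^{S_m}$.

Let $\Theta_\nu$ be the diagonal entries of the matrix
$\ell(\sg^{-m}\sG)$ in this basis. Their sum is $n_0$. For a monomial
$M\neq1$, let $O$ be the operator with eigenvalues
$\sum_jx_j^{-1}M(x-x_j)$. It is a series of products of at least two
$\sT$'s. Its leading term is $m\sum_jM(x-x_j)\,\partial^{-1}$. By
Lemma~\ref{reduce},
\begin{equation}\label{avg}
\frac1{mn_0}\sum_\nu\Theta_\nu\sum_jM(x-x_j)=\ell(\xi),
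\end{equation}
with $\xi\in R_0$ independent of $m$.

To compute $\Theta_\nu$ we use Kadell's integral \cite{Ka}. For a
positive integer $\kappa$ it gives
\begin{multline*}
\int_{[0,1]^m}P_\nu(y)P_\nu(y^{-1})\prod_iy_i^{\alpha-(m-1)\kappa-1}
(1-y_i)^{\kappa-1}\prod_{i<j}(y_i-y_j)^{2\kappa}\,dy\\
=m!\,\Gamma(\kappa)^m\prod_{i<j}(x_{ij})_\kappa^2\Big/\prod_{i,j}(\alpha+x_{ij})_\kappa.
\end{multline*}
For an integer $0\le a<\kappa$, the coefficient of $(\alpha+a)^{-m}$ is
a constant term. We divide it by the constant term norm
$m!\prod_{i<j}(x_{ij})_\kappa/(x_{ij}+1-\kappa)_\kappa$ of $P_\nu$. The
result is that the coefficient of $P_\nu$ in $\sG P_\nu$, expanded at
the origin, is
\[
\Theta^\circ_\nu=\prod_{i,j}\frac{(1-\kappa-x_{ij})_a}{(1-x_{ij})_a}.
\]
This identity is rational in $\kappa$, so it holds at $\kappa=-r/m$.

The matrix $\sg^{-m}\sG$ has entries in $\C[\omega]$. On this ring,
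$\ell(\varphi)$ is the ratio of the constant terms of $\varphi\sg^m$ and
$\sg^m$. Hence
\begin{equation}\label{theta}
\Theta_\nu^\circ=\binom{ma+m+r-1}{m+r-1}\Theta_\nu.
\end{equation}
The multisets $\{x_{ij}+\kappa\}$ and $\{x_{ij}\}$ agree modulo $\Z$. So
both sides are rational in $a$, and \eqref{theta} holds for all $a$.

Let $a=-k+\eta$ with $\eta\to0$. The factor $(i,i)$ of
$\Theta_\nu^\circ$ is asymptotic to $-\Gamma(k)\eta/(\kappa)_k$. The
factor $(i+1,i)$, read cyclically, has a pole exactly when $d_i<k$, with
residue
\[
\frac{(-1)^{d_i+1}(x_{i+1,i})_k}{d_i!\,(k-1-d_i)!}.
\]
This is the corresponding residue in $\varpi_d$. Every other factor
tends to $(x_{ij})_k/(x_{ij}+\kappa)_k$. Since $r\ge km$, some $d_i$ is
at least $k$. The leading terms are those with exactly one such index,
which we rotate to be $m$. Thus
\[
\sum_\nu\Theta^\circ_\nu\Phi(x)=(-\Gamma(k))^m\cL_m(\Phi)\,\eta+O(\eta^2).
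\]
For $\Phi=1$, this and \eqref{theta} give the stated value of
$\cL_m(1)$. Then \eqref{avg} gives
$\langle M\rangle_m=\ell(\xi)|_{a=-k}$. This is rational in $m$ and
$\kappa$, and it vanishes at $m=0$.

It remains to remove the denominators $j+m(1-\kappa)$. The poles of
$\varpi_d$ with $\kappa>1$ have the form $b/l$ with $0<l<b<k$. This
finite set is independent of $m$, and $\cL_m(1)$ has no zeros. So for
large $m$ there is no pole at $\kappa=1+j/m$, and these denominators
cancel. Proposition~\ref{moments} is proved. \qed

\section{Equivalence of the two theories}\label{equiv}

We use Teleman's classification \cite{Te} in the following form. After
extending scalars, a CohFT whose degree zero part is semisimple equals
\begin{equation}\label{tel}
R\cdot\bigoplus_\lambda\exp\Big(-\sum_{j\ge0}a_{\lambda j}\kappa_j\Big)
\end{equation}
for a symplectic $R(z)$, where the $\kappa_j$ are the Arbarello-Cornalba
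classes. Its restriction to $M_{g,r}$ is
\[
\sum_\lambda\exp\Big(-\sum_ja_{\lambda j}\kappa_j\Big)
\prod_i\big(R^{-1}(\psi_i)\gamma_i\big)_\lambda.
\]
These restrictions determine $R$ and the summands, up to signs and order.

\subsection{The Hilbert scheme over smooth curves}
Put
\[
\mathcal V_\lambda=\frac{\widehat F(x^0)V_\lambda}
{\prod_{\alpha\in T_\lambda Y}(u\alpha)^{1/2}\gamma(\alpha/z)},\qquad
\chi^{(j)}_\lambda(z)=(\hbar^{-n/2}\det V|_\lambda)^j\,
\frac{V_\lambda(Qq^j)}{V_\lambda(Q)}.
\]
By Lemma~\ref{wkb}, $z\log\mathcal V_\lambda$ and $\chi_\lambda^{(j)}$
are power series in $z$.

\begin{lemma}\label{smooth}
With $z=c_1(T_\pi)$ under the push-forward,
\[
Z_g(j_1,\dots,j_r)=\sum_{|\lambda|=n}\exp\pi_*(z\log\mathcal V_\lambda)
\prod_i\chi_\lambda^{(j_i)}(-\psi_i).
\]
\end{lemma}

\pf We localize. The constant quasimap at $\lambda$ has virtual tangent
bundle $T_\lambda Y\otimes R\pi_*\oh$. By Grothendieck-Riemann-Roch, it
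contributes the stated summand with $V_\lambda$ replaced by $1$. Divide
the other contributions at $\lambda$ by this one.

The fixed loci are the double nested Hilbert schemes of the fibers. They
and their virtual classes are cut out by sections of tautological
bundles on products of symmetric powers of the curve \cite{Mo}. So each
contribution is the push-forward, from a fiber power of the curve, of a
universal polynomial in diagonals, markings and tangent classes. It is
therefore a universal polynomial in the $\pi_*z^l$ and the $z|_{x_i}$.
Such a polynomial is determined by its equivariant values on disjoint
unions of affine lines with independent rotations. There the sum of the
contributions is a product of vertices, which agrees with the formula.
\qed

\medskip
Terms of $\log\mathcal V_\lambda$ of order $z^{-1}$ are killed by
$\pi_*$. So $Z_g$ is rational along $\hbar=1$ by Lemma~\ref{wkb}.

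\subsection{The orbifold}
Let $e=\e_1\e_2\e_3\e_4$, with $e^{1/2}\equiv-\e_1\e_3$ modulo $\delta$,
and define
\[
\sK1_\mu=\frac{p_\mu}{\fz(\mu)}\prod_i\frac1{e^{1/2}\prod_j\gamma(\mu_i\e_j/z)}.
\]
The theory of $BS_n$ is a sum of theories of a point, with orthonormal
canonical basis $s_\lambda$ \cite{JK}. The theory of $\X$ is its twist by
an inverse Euler class, and $\sK$ is the corresponding operator in
Tseng's quantum Riemann-Roch theorem \cite{Ts}; compare \cite{PT}.
Givental's formalism \cite{Gi} then gives the following. There is an
invertible formal change of coordinates $\tau\mapsto(\tau_\lambda)$ such
that
\begin{equation}\label{giv}
\sK S_\tau\gamma=\sum_\lambda e^{\tau_\lambda/z}
\big(R_\tau^{-1}(-z)\gamma\big)_\lambda s_\lambda,
\end{equation}
with $R_\tau$ a power series in $z$. The translate of $\Omega^\tau$ by
$z-zc(-z)$ has the form \eqref{tel}, with $R=R_\tau$ and
$\sum_ja_{\lambda j}z^j=\log(R_\tau^{-1}(z)c(-z))_\lambda$.

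\medskip\noindent\textsc{Proof of Theorem~\ref{main}, (1) and (2):}
Put $\rho_\lambda=(e^{1/2}\prod_j\gamma(\e_j/z))^{-n}v_\lambda$. We claim
that
\begin{equation}\label{KI}
\sK I^{(j)}=\sum_{|\lambda|=n}\chi_\lambda^{(j)}\rho_\lambda s_\lambda.
\end{equation}
By $\Gamma(x+1)=x\Gamma(x)$, changing the last weight from $\e_4$ to
$\e_4-z$ multiplies $e^{(m-1)/2}\Gamma_m$ by $r_0(m)$. So for $j=0$ the
claim is Theorem~\ref{vertex}. For general $j$, shift $\e_3$ by $jz$,
keeping $\e_1,\e_2$ fixed. This multiplies $\widehat F(x^0)V_\lambda$ by
$\chi_\lambda^{(j)}$, and it multiplies $b_m$ by $r_j(m)/r_0(m)$. The
claim now follows from \eqref{Gm} and \eqref{norm}.

Let $\tau_\lambda$ be the coefficient of $z^{-1}$ in $\log v_\lambda$,
and let $\tau$ be the corresponding point. Comparing \eqref{giv} with
\eqref{KI} shows that no $S_\tau^{-1}I^{(j)}$ has negative powers of
$z$. So this is the point $\tau$ of the introduction, and (1) holds.
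Moreover,
\[
\big(R_\tau^{-1}(-z)c_\X^{(j)}(z)\big)_\lambda
=e^{-\tau_\lambda/z}\chi_\lambda^{(j)}\rho_\lambda.
\]
On $M_{g,r}$ we have $\kappa_j=\pi_*(-z)^{j+1}+\sum\psi_i^j$. So the
right side of (2) is
\[
N^{g-1}\sum_\lambda\exp\pi_*(z\log\rho_\lambda)\prod_i\chi_\lambda^{(j_i)}(-\psi_i).
\]

Now apply Stirling's formula to \eqref{norm}, ignoring factors $e^{C/z}$
with $C$ independent of $z$. With $\bar\alpha=\delta-\alpha$, we find
\[
\frac{f(\alpha)}{f(\e_1)}\sim\Big(\frac{\alpha\bar\alpha}{\e_1\e_2}\Big)^{1/2}
\frac{\gamma(\alpha/z)\gamma(\bar\alpha/z)}{\gamma(\e_1/z)\gamma(\e_2/z)},\qquad
(-u)^{k-1}(\e_3+1)_{k-1}\sim\frac{(-\e_4/\e_3)^{1/2}}{\gamma(\e_3/z)\gamma(\e_4/z)}.
\]
Hence $\mathcal V_\lambda\sim\pm N^{-1/2}\rho_\lambda$. Since
$\pi_*z=2-2g$, Lemma~\ref{smooth} gives (2). \qed

\subsection{The cohomological limit}\label{limit}
Let $\e_3\to\infty$ with $u\e_3=iU$ fixed, so that $Q=-e^{iU}$. Multiply
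$H_\mu$ by $(\e_3\e_4)^{(n-\ell(\mu))/2}$, choosing the root so that
$u(\e_3\e_4)^{1/2}\to U$. Then $I^{(0)}$ tends to the analogue of
\eqref{hodge} with only the weights $\e_1,\e_2$ and with $U$ in place of
$u$. Up to a scalar, $\sK$ tends to the operator for $\Sym^n\C^2$.

The $\mu$ component of the limit is polynomial in $\e_1,\e_2$ and
homogeneous of degree $\ell(\mu)-n$ in $\e_1,\e_2,z$. As $\lambda_g^2=0$
for $g>0$, the limit has the form
\[
1+\big(U1_{(2)}+h(U)\delta\big)z^{-1}+O(z^{-2})
\]
for a scalar series $h$. So $c_\X^{(0)}\to1$ and
$\tau\to U1_{(2)}+h(U)\delta$. The translation disappears, and we are
left with the theory of $\Sym^n\C^2$ with the twisted quantum parameter
$U$ of \cite{BG}.

In particular, the limits of the $\partial_U\tau_\lambda$ are the
eigenvalues of quantum multiplication by $1_{(2)}$, plus a common
scalar. These eigenvalues are distinct \cite{BG,OP2}. Therefore the series
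\[
\chi_\lambda^{(1)}(0)=(-\e_4/\e_3)^n\exp(\partial\tau_\lambda/\partial\e_3)
\]
are distinct. This is all that we need from the limit.

\begin{remark}
On the Hilbert scheme the same limit is $u\to0$, in which $K$-theory
becomes cohomology. Finite differences in $j$ of $c_Y^{(j)}$ and
$c_\X^{(j)}$ become iterated derivatives of the unit under the two
quantum connections. The constant map of \cite{BG} intertwines these
connections, and it takes the place of $L(z)$. Part (3) then has no
boundary terms. It reads as the correspondence of \cite{PT}, and in
genus zero as that of \cite{BG}.
\end{remark}

\subsection{Nodal curves}
\textsc{Proof of Theorem~\ref{main}, (3):}
We have $\chi_\lambda^{(j)}(0)=\chi_\lambda^{(1)}(0)^j$. Let $j,j'$ range
below the number of partitions of $n$. By Lemma~\ref{smooth} and the
distinctness just proved, the matrix $Z_0(j,j',0)$ is invertible. By
\eqref{degen}, the corresponding $c_Y^{(j)}$ form a basis. By (2), so do
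the $c_\X^{(j)}$.

The theory $\Omega^Y$ is semisimple, since at $Q=0$ it is diagonal in
the basis of fixed points. So it has the form \eqref{tel}, with some
matrix $R_Y$. We read off its data from \eqref{degen} and
Lemma~\ref{smooth}. Let $\mathcal V'_\lambda$ be $\mathcal V_\lambda$
with the $z^{-1}$ term of its logarithm removed. Then
\[
\sum_ja_{\lambda j}(-z)^j=\log\mathcal V'_\lambda,\qquad
\big(R_Y^{-1}(-z)c_Y^{(j)}(z)\big)_\lambda=\chi_\lambda^{(j)}\mathcal V'_\lambda.
\]

Capped vertices with descendants are rational in $Q$ \cite{Sm,AO}. In
their basis the inverse metric has matrix $Z_0(j,j',0)$, so it is
rational along $\hbar=1$. By Lemma~\ref{wkb}, the same holds for every
term of the graph sum \eqref{tel}, in which the square roots occur in
pairs. We may therefore set $Q=-t_3$.

After this substitution,
$\mathcal V'_\lambda=\pm N^{-1/2}e^{-\tau_\lambda/z}\rho_\lambda$. Thus
$\Omega^Y$ and $N^{g-1}\Omega^\X$ arise from the same sum of rank one
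theories. Their matrices are $R_Y$ and $N^{1/2}R_\tau$, once the signs
are chosen compatibly. Put $L=N^{1/2}R_\tau R_Y^{-1}$. This map is
symplectic, it sends $c_Y^{(j)}(-z)$ to $c_\X^{(j)}(-z)$ for every $j$,
and $L\cdot\Omega^Y=N^{g-1}\Omega^\X$. It is unique because the
$c_Y^{(j)}$ span. \qed

\begin{thebibliography}{99}
\bibitem{AO} M. Aganagic and A. Okounkov, \emph{Quasimap counts and Bethe eigenfunctions}, Mosc. Math. J. 17 (2017).
\bibitem{BEG} Y. Berest, P. Etingof and V. Ginzburg, \emph{Finite-dimensional representations of rational Cherednik algebras}, IMRN (2003).
\bibitem{BS} A. Brini and Y. Schuler, \emph{Refined Gromov-Witten invariants}, arXiv:2410.00118.
\bibitem{BG} J. Bryan and T. Graber, \emph{The crepant resolution conjecture}, arXiv:math/0610129.
\bibitem{CKM} I. Ciocan-Fontanine, B. Kim and D. Maulik, \emph{Stable quasimaps to GIT quotients}, J. Geom. Phys. 75 (2014).
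\bibitem{DG} C. Dunkl and V. Gorin, \emph{Eigenvalues of Heckman-Polychronakos operators}, Algebr. Comb. 8 (2025), 1547--1566.
\bibitem{ELSV} T. Ekedahl, S. Lando, M. Shapiro and A. Vainshtein, \emph{Hurwitz numbers and intersections on moduli spaces of curves}, Invent. Math. 146 (2001).
\bibitem{FP} C. Faber and R. Pandharipande, \emph{Hodge integrals and Gromov-Witten theory}, Invent. Math. 139 (2000).
\bibitem{GPS} A. Giacchetto, R. Pandharipande and Y. Schuler, \emph{Membranes and maps}, arXiv:2609.02409.
\bibitem{Gi} A. Givental, \emph{Gromov-Witten invariants and quantization of quadratic Hamiltonians}, Mosc. Math. J. 1 (2001).
\bibitem{HS} D. Holmes and Y. Schuler, \emph{Experiments with membranes, maps and sheaves}, arXiv:2609.03152.
\bibitem{JK} T. Jarvis and T. Kimura, \emph{Orbifold quantum cohomology of the classifying space of a finite group}, Contemp. Math. 310 (2002).
\bibitem{Ka} K. Kadell, \emph{An integral for the product of two Selberg-Jack symmetric polynomials}, Compositio Math. 87 (1993), 5--43.
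\bibitem{Lee} Y.-P. Lee, \emph{Quantum $K$-theory I: Foundations}, Duke Math. J. 121 (2004).
\bibitem{Ma} I. G. Macdonald, \emph{Symmetric functions and Hall polynomials}, second edition, Oxford, 1995.
\bibitem{Mo} S. Monavari, \emph{Double nested Hilbert schemes and the local stable pairs theory of curves}, Compos. Math. 158 (2022); \emph{The refined local Donaldson-Thomas theory of curves}, arXiv:2506.14359.
\bibitem{Nek} N. Nekrasov, \emph{BPS/CFT correspondence: non-perturbative Dyson-Schwinger equations and $qq$-characters}, JHEP (2016).
\bibitem{NO} N. Nekrasov and A. Okounkov, \emph{Membranes and sheaves}, Algebr. Geom. 3 (2016).
\bibitem{NS} N. Nekrasov and S. Shatashvili, \emph{Quantization of integrable systems and four dimensional gauge theories}, arXiv:0908.4052.
\bibitem{N1} D. Nesterov, \emph{Gromov-Witten/Hurwitz wall-crossing}, arXiv:2208.00889.
\bibitem{N2} D. Nesterov, \emph{On the Hilbert-Chow crepant resolution conjecture}, arXiv:2601.03036.
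\bibitem{Ok} A. Okounkov, \emph{Lectures on $K$-theoretic computations in enumerative geometry}, arXiv:1512.07363.
\bibitem{OP1} A. Okounkov and R. Pandharipande, \emph{The equivariant Gromov-Witten theory of $\mathbb P^1$}, Ann. of Math. 163 (2006).
\bibitem{OP2} A. Okounkov and R. Pandharipande, \emph{Quantum cohomology of the Hilbert scheme of points in the plane}, Invent. Math. 179 (2010).
\bibitem{PT} R. Pandharipande and H.-H. Tseng, \emph{Higher genus Gromov-Witten theory of $\Hilb^n(\C^2)$ and CohFTs associated to local curves}, arXiv:1707.01406; \emph{The Hilb/Sym correspondence for $\C^2$: descendents and Fourier-Mukai}, arXiv:1807.06969.
\bibitem{RZ} Y. Ruan and M. Zhang, \emph{The level structure in quantum $K$-theory and mock theta functions}, arXiv:1804.06552.
\bibitem{Sm} A. Smirnov, \emph{Rationality of capped descendent vertex in $K$-theory}, arXiv:1612.01048.
\bibitem{Te} C. Teleman, \emph{The structure of 2D semi-simple field theories}, Invent. Math. 188 (2012).
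\bibitem{Ts} H.-H. Tseng, \emph{Orbifold quantum Riemann-Roch, Lefschetz and Serre}, Geom. Topol. 14 (2010).
\end{thebibliography}

\end{document}
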